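# The David–Eynard Delaunay model converges to Liouville quantum gravity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the random Delaunay triangulation of David and Eynard converges to the unit-area $\sqrt{8/3}$-Liouville quantum sphere. The same holds for the conformal uniformization of a Weil–Petersson random sphere with many cusps. The two embeddings are asymptotically equal, and the rescaled hyperbolic metric converges jointly to the Liouville metric.

## 1. Results

Let $X$ be a complete hyperbolic sphere with $n$ labelled cusps, and let $\bar X$ be $X$ with its cusps filled in. Identify $\hat{\mathbb C}$ with the boundary $S^2$ of the Poincaré ball, with $0,1,\infty$ equally spaced on the equator. There are two canonical embeddings of $\bar X$:

* the uniformization $u:\bar X\to S^2$;
* Rivin's isometry $\iota:\bar X\to\partial P$ onto the boundary of a convex ideal polyhedron [R].

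We take both to preserve orientation and to send the first three cusps to $0,1,\infty$. Let $z_i$ and $w_i$ be the images of the $i$-th cusp under $\iota$ and $u$. The faces of $P$ form the Delaunay triangulation of the $z_i$.

David and Eynard [DE] put Lebesgue measure on the circumcircle intersection angles of this triangulation. Charbonnier, David and Eynard [CDE] showed that the resulting law of $(z_i)$ is obtained by sampling $X$ from the Weil–Petersson measure. The central conjecture of these papers is that this point process converges to Liouville quantum gravity (LQG) with $\gamma=\sqrt{8/3}$.

Let $h$ be the field of the unit-area $\gamma$-LQG sphere, with three independent area-typical points sent to $0,1,\infty$. Let $\mu_h$ and $D_h$ be its measure and metric, normalized to give the standard Brownian sphere. Put $c_{\rm wp}=2\pi/\sqrt{3c_0}$, where $c_0$ is the first zero of the Bessel function $J_0$.

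**Theorem 1.** *Let $X$ be Weil–Petersson distributed with $n$ cusps, and let $d_{ij}$ be the distance between the horocycles of length one around cusps $i$ and $j$. As $n\to\infty$,*
$$\Big(\frac1n\sum_i\delta_{z_i},\ \Big\{\Big(z_i,z_j,\frac{d_{ij}}{c_{\rm wp}n^{1/4}}\Big)\Big\}_{i,j}\Big)\Longrightarrow\Big(\mu_h,\ \{(z,w,D_h(z,w))\}_{z,w\in S^2}\Big)$$
*for the weak and Hausdorff topologies. Moreover $\sup_{\bar X}|\iota-u|\to0$ in probability. In particular, the same convergence holds with $w_i$ in place of $z_i$.*

By Girsanov's theorem, the moment measures of $\mu_h$ are Liouville correlation functions [DKRV]. Exchangeability therefore gives the following.

**Corollary 2.** *For fixed $k$, the law of $(z_4,\dots,z_k)$ converges weakly to the probability measure with density proportional to*
$$\langle V_\gamma(0)V_\gamma(1)V_\gamma(\infty)V_\gamma(z_4)\cdots V_\gamma(z_k)\rangle .$$
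*So does the image of the normalized Weil–Petersson volume under the forgetful map $\mathcal M_{0,n}\to\mathcal M_{0,k}$.*

### Previous results

The paper [CDE] gives the volume identity above, a maximality property of the density, and lower bounds on volume growth. Budd and Curien [BC] proved that $X$ converges to the Brownian sphere as an abstract metric measure space. This does not control either embedding. To my knowledge, even non-degeneracy of the limiting law of $z_4$ or $w_4$ was open.

Convergence of embeddings to LQG is known for mated-CRT maps [GMS] and for the Cardy embedding of uniform triangulations [HS]. Preprints from 2026 treat FK maps [O], tree-weighted maps [H, HY], and circle packings of simple triangulations [HWWM]. All of these use a mating-of-trees encoding by a planar walk. I know of no such encoding for the Weil–Petersson measure. The Delaunay model has a further difficulty: its triangulation depends non-locally on $X$ and has arbitrarily thin triangles.

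### Method

There are two new ingredients.

1. Section 3 proves deterministic compactness and rigidity theorems for ideal polyhedra, with no assumption on combinatorics or angles. Deducing conformality from a Schwarz lemma is an idea from circle packing [HR]. Results for non-degenerate Delaunay triangulations are in [LSW, DW].
2. Sections 4 and 5 give a Markov property for regions bounded by geodesics, and show that such regions meet every continuum. This replaces the mating of trees.

Sections 6–8 pass from good annuli to rectifiable limit curves, exclude degeneration by transverse crossings, and identify the limit by germ triviality and Möbius covariance. This scheme appears in [O] for FK maps; see also [MT] for rigidity of the Brownian sphere. We use no result of those papers. We do not address the separate conjecture of [CDE] on the graph metric of the Voronoi diagram.

## 2. Cited inputs

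Conformal and quasiconformal maps may reverse orientation. We write $\operatorname{Mod}$ for conformal modulus, and $\operatorname{Mod}(E,F)$ for the modulus of the paths joining $E$ to $F$. We use three standard facts [V].

* $\operatorname{Mod}(\{z\},F)=0$ if $F$ is compact and $z\notin F$.
* For continua of spherical diameter at least $c$, $\operatorname{Mod}(E,F)$ is bounded below, and it tends to infinity as their distance tends to zero.
* A homeomorphism $f$ with $\operatorname{Mod}(fE,fF)\le C\operatorname{Mod}(E,F)$ for all disjoint continua is quasiconformal.

### Weil–Petersson spheres

**(T1) Tree encoding** [BC]. Let $X$ have $m+2$ cusps, including an *origin* $x$ and a *root* $o$. The cut locus of $x$ is almost surely a plane binary tree whose leaves are the other cusps. Each edge $e$ is dual to a simple geodesic $e^*$ from $x$ to $x$. These geodesics cut $X$ into ideal triangles, one per internal vertex, and punctured monogons, one per leaf.

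At each internal vertex, the three Penner lengths $\lambda_e$ are the sides of a Euclidean triangle. The tree and the angles of these triangles determine $X$. The only constraint is that the two angles opposite an internal edge sum to less than $\pi$. (The angles in [BC] are the supplementary ones.)

The Weil–Petersson law $\mathbb P_m$ is proportional to Lebesgue measure on the angles, summed over trees. The total Lebesgue volume $V_m$, with $V_1=1$, satisfies $V_m\sim C\zeta_c^{-m}m^{-3/2}$ for some $\zeta_c>0$ [MZ, BC].

**(T2) Scaling limit** [BC, Theorems 2 and 24 and the proof of Theorem 2]. For $v\in\bar X$, let $v^\circ$ be a nearest point outside the cusp neighbourhoods of boundary length one. For a cusp, take any point of its horocycle. Put $d^\circ(v,w)=d_{\rm hyp}(v^\circ,w^\circ)$.

After rescaling, the contour process and the labels $\log\lambda_e$ converge to the Brownian snake, and the leaves become equidistributed in contour time. Jointly, the distances $d^\circ/(c_{\rm wp}m^{1/4})$ between cusps converge uniformly to the Brownian-sphere metric. The origin corresponds to the minimum label, and the cusps are $o(m^{1/4})$-dense for $d^\circ$.

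### The Brownian sphere

Let $\mathbb N_s$ be the law of the Brownian snake $\omega=(\mathbf e,Z)$ of duration $s$. The Brownian sphere is a quotient of both trees $\mathcal T_{\mathbf e}$ and $\mathcal T_Z$. Their roots project to independent area-typical points $o$ and $x$. The following facts are from [LG]; see also [AJKM].

**(B1)** The geodesics to $x$ are the images of the ancestral lines of $\mathcal T_Z$, and distance to $x$ is $Z-\min Z$. The geodesics from times $t,t'$ coincide below level $\min_{[t,t']}Z$.

**(B2)** Let $\operatorname{Cut}(x)$ be the set of points with several geodesics to $x$. Let $\operatorname{Geo}(x)$ be the union of the interiors of the geodesics to $x$. These sets are disjoint, and are the images of the skeletons of $\mathcal T_{\mathbf e}$ and $\mathcal T_Z$. A point outside $\operatorname{Geo}(x)$ has one preimage in $\mathcal T_{\mathbf e}$. A point outside $\operatorname{Cut}(x)$ has one preimage in $\mathcal T_Z$. The points with three geodesics are the branch points of $\mathcal T_{\mathbf e}$.

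We also use Aldous's decomposition [A].

**(B3)** The branch point of three uniform leaves cuts $\mathcal T_{\mathbf e}$ into three rescaled independent copies of itself, with Dirichlet$(\frac12,\frac12,\frac12)$ mass proportions.

### Liouville quantum gravity

**(L1)** The space $(S^2,D_h,\mu_h)$ is the Brownian sphere. With its three marked points, it determines $h$ up to complex conjugation [MS]. The measure and the internal metrics are local, conformally covariant functions of the field. Adding a constant $c$ multiplies them by $e^{\gamma c}$ and $e^{\gamma c/4}$ respectively [GM].

**(L2)** On a disc whose closure avoids $0,1,\infty$, the law of $h$ is absolutely continuous with respect to that of a Gaussian free field (GFF). Modulo additive constants the two laws are equivalent. This follows from the explicit law in [DKRV, AHS] and the Cameron–Martin theorem. In particular, the germ $\sigma$-field of $h$ at a fixed $z\ne0,1,\infty$ is trivial.

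**(L3)** [MQ, Section 4.1]. Let $\mathsf h$ be a whole-plane GFF, normalized away from $B(z,1)$. Let $\mathcal F_k$ be generated by the field outside $B(z,8^{-k})$, and let $\mathfrak h_k$ be its harmonic extension. Call $k$ *tame* if $\mathfrak h_k$ oscillates by at most $L$ on $B(z,\frac{15}{16}8^{-k})$.

For $L$ large, the probability that more than $K/4$ of the indices $k\le2K$ are not tame is $O(8^{-5K})$. For tame $k$, consider the conditional law of $\mathsf h(z+8^{-k}\cdot)-\mathfrak h_k(z)$ on $B(0,7/8)$, given $\mathcal F_k$. It has a density of $L^2$ norm at most $C_L$ with respect to the zero-boundary GFF of the unit disc.

## 3. Ideal polyhedra

This section is deterministic. All polyhedra have non-empty interior, as ours do almost surely.

**Proposition 3.1.** *Let $X_n$ be cusped spheres whose cusps become dense in $S^2$ under $u_n$. Then $F_n=\iota_n\circ u_n^{-1}$ is precompact for uniform convergence. Every limit is a quasiconformal homeomorphism of $S^2$.*

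*Proof.* For $v$ inside a face of $P_n$, let $\mathcal N(v)\in S^2$ be the endpoint of the outward normal ray. By convexity, $\mathcal N$ is injective. Its derivative is an isometry from the hyperbolic metric to the visual metric seen from $v$. So its Euclidean derivative has size
$$\frac{2|v-\mathcal N(v)|^2}{(1-|v|^2)^2}\ge\frac12. \tag{3.1}$$
Thus $\partial P_n$ has Euclidean area at most $16\pi$. Since $F_n$ is conformal onto $\partial P_n$, its Dirichlet energy is at most $32\pi$.

We claim that if Jordan curves on $\partial P_n$ shrink to a point $q$, then one of their two sides shrinks to $q$. Otherwise, along a subsequence, there are points on opposite sides converging to $v,w\ne q$. Work in the Klein model. The ray from $q$ pointing away from $v$ contains at most one point of $S^2$, and the same holds for $w$. So some $a\in\{0,1,\infty\}$ has $q\notin[v,a]\cup[w,a]$. Each of these segments lies in an open half-space whose closure misses $q$. The intersection of $\partial P_n$ with an open half-space is connected. Both points are therefore on the same side as $a$, a contradiction.

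The Courant–Lebesgue lemma gives small circles around each point whose $F_n$-images are uniformly short. The claim and the three-point normalization now give equicontinuity.

Let $F$ be a limit. The cusps are dense, so $F(S^2)\subset S^2$. In the Klein model, any Hausdorff limit of $P_n$ contains a triangle and has its boundary in $S^2$, so it is the whole ball. Hence $F$ is onto and $|\mathcal N(v)-v|\to0$ uniformly.

Extend a smooth function $\phi$ on $S^2$ homogeneously with degree zero. By (3.1),
$$\int_{S^2}|\nabla(\phi\circ F_n)|^2\le\int_{\partial P_n}|\nabla\phi|^2\le4\int_{S^2}|\nabla\phi|^2+o(1).$$
So $\operatorname{Mod}(E,E')\le4\operatorname{Mod}(FE,FE')$ for continua with disjoint images. In particular, $F$ collapses no non-trivial continuum. Its fibres are connected, because it is the uniform limit of the homeomorphisms $F_n/|F_n|$. Thus $F$ is a homeomorphism, and it is quasiconformal. ∎

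**Lemma 3.2.** *Let $\sigma_0,\sigma_1:\mathbb R/\ell\mathbb Z\to\mathbb C$ be unit-speed convex polygons, with $0$ strictly inside $\sigma_1$. Then $|\sigma_1|>|\sigma_0|$ cannot hold everywhere.*

*Proof.* Suppose it does. Moving the origin to its nearest point in the convex hull of $\sigma_0$ does not increase $|\sigma_0|$. After a further small translation, we may assume that $0$ is strictly inside both polygons.

The functions $F_i=|\sigma_i|^2/2$ satisfy $\ddot F_i\le1$ as distributions. The quantity $p=(2F-\dot F^2)^{1/2}$ is bounded below for both. The total angle around $0$ is
$$\Theta(F)=\int\frac{p}{2F}\,ds,$$
so $\Theta(F_0)=\Theta(F_1)=2\pi$. For smooth $F$, a direct computation gives the first variation
$$\delta\Theta=-\int\frac{1-\ddot F}{p^3}\,\delta F\,ds .$$
The bound $\ddot F\le1$ and the lower bound on $p$ are preserved by mollification and by convex combinations. Interpolating linearly between the mollified functions and passing to the limit gives
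$$\Theta(F_1)-\Theta(F_0)\le-\frac{\ell\,\min(F_1-F_0)}{(2\max F_1)^{3/2}}<0,$$
a contradiction. ∎

**Theorem 3.3 (local rigidity).** *Let $P_n,P_n'$ be ideal polyhedra whose vertices become dense in $S^2$. Let $j_n$ be isometries between open subsets of their boundaries, cusps included. Let $f:V\to V'$ be a quasiconformal map between domains of $S^2$.*

*Suppose that whenever $v_n\in\partial P_n$ tends to $z\in V$, the point $j_nv_n$ is eventually defined and tends to $f(z)$. Suppose the same for $j_n^{-1}$ and $f^{-1}$. Then $f$ is conformal.*

*Proof.* The statement is local, so use upper half-space coordinates $(z,t)$ with $V,V'\subset\mathbb C$. At a vertex $v$, take horoballs at $v$ and $j_nv$ that cut out corresponding cusp neighbourhoods. Let $g_n(v)$ be the ratio of the second Euclidean diameter to the first.

For a disc $D=B(c,R)$, put $\varrho_D(z)=(R^2-|z-c|^2)/2R$. For a half-plane, let $\varrho_D$ be the signed distance to its boundary. We first prove a Schwarz lemma. If $\bar D\subset V$ and $f(\bar D)\subset D'$, where $D'$ is an open disc or half-plane, then for large $n$
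$$g_n(v)\,\varrho_D(v)\le\varrho_{D'}(j_nv)\quad\text{for all vertices }v\in D. \tag{3.2}$$

Let $\phi=(R^2-|z-c|^2-t^2)/(2Rt)$. This is the hyperbolic sine of the signed distance to the plane over $\partial D$, and it is a linear form in the hyperboloid model. Let $\phi'$ be the analogous function for $D'$, pulled back by $j_n$. At a cusp $v$, the ratio $\phi/\phi'$ tends to $g_n(v)\varrho_D(v)/\varrho_{D'}(j_nv)$.

Suppose the maximum of this limit over the vertices in $D$ is $\lambda>1$, attained at $v$. Let $\Sigma$ be a face of $P_n$ at $v$. For large $n$, the empty circumdisc of every face of $P'_n$ meeting $j_n\Sigma$ is compactly contained in $D'$. On these faces $\phi'$ is positive and has negative inward normal derivative.

When a geodesic of $\partial P'_n$ crosses an edge, its tangent jumps by a positive multiple of the sum of the two inward normals. So the derivative of $\phi'$ jumps downward. In a Klein chart of $\Sigma$, after division by the timelike coordinate, $\phi$ is therefore affine and $\phi'$ is concave and piecewise affine. The concave function $\lambda\phi'-\phi$ is non-negative at the vertices of $\Sigma$, since $\varrho_D\le0$ at vertices outside $D$. Hence $\phi\le\lambda\phi'$ on every face at $v$.

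Now move $v$ and $j_nv$ to $\infty$, so that corresponding horoballs have equal height. Arrange that $D$ and $D'$ become $\{|z|>r\}$ and $\{|z|>r'\}$. Near the cusp, the two surfaces are vertical cylinders over convex polygons $\sigma_0,\sigma_1$, and $j_n$ preserves height and arclength. We have
$$\phi=\frac{|\sigma_0|^2+t^2-r^2}{2rt},\qquad \phi'=\frac{|\sigma_1|^2+t^2-r'^2}{2r't}.$$
Letting $t\to\infty$ gives $\lambda=r'/r$. Then $\phi\le\lambda\phi'$ reads $|\sigma_1|^2\ge|\sigma_0|^2+r'^2-r^2>|\sigma_0|^2$. The outer half-planes of the sides of $\sigma_1$ lie in $D'$, so $0$ is strictly inside $\sigma_1$. This contradicts Lemma 3.2 and proves (3.2).

At almost every point, $f$ has an invertible derivative. Fix such a point. After Euclidean isometries, it is $0$ and
$$f(x+iy)=\lambda_1x+i\lambda_2y+o(|x|+|y|),\qquad\lambda_1\ge\lambda_2>0.$$
Take vertices $v_n\to0$. Fix $L,\eta>0$. For small $\varepsilon$, apply (3.2) with $D=\varepsilon B(-iL,L+1)$ and $D'=\{\operatorname{Im}z<(1+\eta)\lambda_2\varepsilon\}$. This gives
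$$\limsup g_n(v_n)\le(1+\eta)\lambda_2\,\frac{2L+2}{2L+1}.$$
So $\limsup g_n(v_n)\le\lambda_2$. The same argument for $j_n^{-1}$ gives $\limsup 1/g_n(v_n)\le1/\lambda_1$. Hence $\lambda_1=\lambda_2$ almost everywhere, and $f$ is conformal. ∎

## 4. Cells

In this section the field is either a sphere field of any area or a GFF. *Sample points* are an infinite i.i.d. sequence from the area measure of the region considered. By (L2), local almost sure statements that are unaffected by additive constants pass between these fields.

Let $\Delta$ be a round disc with closure in $\mathbb C\setminus\{0,1\}$, and let $x\in\Delta$ be a sample point. Let $y$ have three geodesics to $x$, with $D_h(x,y)<D_h(x,\partial\Delta)$. The union $G$ of these geodesics lies in $\Delta$.

By (B1) and (B2), $G$ is a connected graph with two independent cycles. Its three complementary components are the images, minus $G$, of the three subtrees of $\mathcal T_{\mathbf e}$ at $y$. Each of the two bounded components $U$ is called a *cell in $\Delta$*. Put $U^{\rm ext}=S^2\setminus(U\cup G)$. Let $\omega_U$ be the snake of the corresponding subtree; its duration is $\mu_h(U)$. A *cell in an open set* is a cell in some disc contained in that set.

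**Lemma 4.1.** *The field and sample points in $\Delta$ determine the cells in $\Delta$. Up to time reversal, they also determine each $\omega_U$ and the contour times of the sample points in $U$.*

*Proof.* The definition of a cell uses only the internal metric of $\Delta$. By (B2), a geodesic from $w\in U$ to $x$ follows $G$ once it hits $G$. So these geodesics, the labels, and $\operatorname{Cut}(x)\cap U$ are locally determined.

The reconstruction of [AJKM] now applies inside $U$. For a sample point $w\in U$, there is a unique arc in $\operatorname{Cut}(x)\cup\{w\}$ from $y$ to $w$. The height of $w$ is the quadratic variation of the label along this arc. The arc and the geodesic from $w$ divide $U$ into a left and a right part, and the contour time of $w$ is the mass of the left part. These times are dense. Exchanging left and right reverses time. ∎

**Lemma 4.2.** *Let $O\subset\mathbb C\setminus\{0,1\}$ be open. Almost surely, every non-trivial continuum in $O$ meets a cell in $O$. Each fixed $z\in O$ almost surely lies in a cell in $O$.*

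*Proof.* Work on the sphere, with the trees rooted at $o=\infty$. Suppose a non-trivial continuum $E$ meets no cell. Passing to a subcontinuum, assume $E\subset W\subset\Delta\subset O$, where $W$ is open and its $D_h$-diameter is less than $D_h(W,\partial\Delta)$. Then
$$E\subset\operatorname{Geo}(x)\cup\{x\}\quad\text{for every sample point }x\in W. \tag{4.1}$$
Indeed, let $w\in W$ lie outside the right side. Choose a branch point $y\in W$ that is a strict ancestor of $w$ in $\mathcal T_{\mathbf e}$. Then $w$ lies in one of the two cells defined by $x$ and $y$.

Fix a sample point $x\in W$. By (B1), the geodesics from rational times cover $\operatorname{Geo}(x)$. By Baire's theorem, $E$ contains an arc $\eta([t_0,t_1])\subset\operatorname{Geo}(x)$, where $\eta$ is a geodesic with $D_h(x,\eta(t))=t$.

For any sample point $x'\in W$, this arc misses $\operatorname{Cut}(x')$, by (4.1). Its preimage in the tree $\mathcal T_Z$ of $x'$ is therefore an arc, and so consists of at most two ancestral segments. Thus
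$$D_h(x',\eta(t))=c(x')+|t-g(x')|\qquad(t_0\le t\le t_1)$$
for some $g(x')\in[t_0,t_1]$. By density this holds for all $x'\in W$. The function $g$ is continuous, and $g(\eta(t))=t$.

By (B1), an interior point of the arc has a neighbourhood $W'\subset W$ from which every geodesic to $x$ passes through $\eta(t_0)$. By the Schoenflies theorem, we may take $W'$ to be a topological disc that the arc cuts in two. On either half, $g$ is continuous and non-constant, so it takes uncountably many values.

For each such value, choose a point $x'$ off the arc and a geodesic segment from $x'$ to $\eta(g(x'))$. These segments are pairwise disjoint, since every point of a segment has $\eta(g(x'))$ as its unique nearest point on the arc. Each segment, followed by $\eta$, is a geodesic to $x$. So each contains a subarc of a geodesic from a rational time. But countably many arcs cannot contain uncountably many disjoint subarcs. This proves the first claim.

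For the second claim, use the whole-plane GFF modulo constants. By the Hewitt–Savage law, the event that $z$ lies in a cell in $B(z,r)$ is determined by the field in $B(z,r)$. Its probability does not depend on $z$ or $r$, and is positive by Fubini's theorem. These events decrease as $r\downarrow0$, and their intersection is a germ event. So the probability is one. ∎

Put $A=\{\frac18<|z|<\frac12\}$ and $A'=\{\frac15\le|z|\le\frac25\}$. An *$(M,\delta)$-barrier at $(z,r)$* is a family of at most $M$ pairs $(U_i,B_i)$ such that:

* $U_i$ is a cell in $z+rA$, and $B_i$ is an open disc of radius less than $r/100$ with $\overline{2B_i}\subset U_i$;
* $D_h(B_i,\partial(2B_i))>\delta\mu_h(U_i)^{1/4}$;
* every continuum crossing $z+rA'$ meets $\bigcup B_i$.

Let $\kappa$ be a measurable $[0,1]$-valued function of snakes, invariant under time reversal. The *cost* of a barrier is $\sum_i\kappa(\omega_{U_i})$.

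**Proposition 4.3.** *There are $M,\delta,p_0>0$ with the following property. Suppose*
$$\sup_{t>0}\int_t^{2t}\mathbb N_s(\kappa)\,\frac{ds}{s}\le p_0. \tag{4.2}$$
*Then almost surely, for every compact $Q\subset\mathbb C\setminus\{0,1\}$, all large $K$, and every $z\in Q\cap10^{-2}8^{-2K}\mathbb Z^2$, at least $K/2$ indices $k\in(K,2K]$ admit an $(M,\delta)$-barrier at $(z,8^{-k})$ of cost less than $8^{-10}$.*

*Proof.* Let $\mathring h$ be the zero-boundary GFF of the unit disc, and fix $\varepsilon>0$. The continua crossing $A'$ form a compact family. So by Lemma 4.2 there are $M,\delta$ for which a barrier at $(0,1)$ exists with probability at least $1-\varepsilon$. Select one measurably. It is also a barrier for $\mathring h+c$, for every constant $c$.

By (B3) and (L2), the intensity measure of the selected snakes is finite and absolutely continuous with respect to $s^{-1}ds\,\mathbb N_s$. Adding $c$ rescales the snakes, and this reference measure is scale invariant. Truncating the density shows that the expected cost tends to zero with $p_0$, uniformly in $c$ and in $\kappa$ satisfying (4.2). Choose $p_0$ so that the expected cost is at most $8^{-10}\varepsilon$. Then, for every $c$, a barrier of the required cost exists with probability at least $1-2\varepsilon$.

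Now take the whole-plane GFF. By Lemma 4.1 and the Hewitt–Savage law, failure at $(z,8^{-k})$ depends only on the field in $z+8^{-k}A$. So it belongs to $\mathcal F_{k+1}$. For tame $k$, its conditional probability given $\mathcal F_k$ is at most $C_L\sqrt{2\varepsilon}$. The probability of more than $K/2$ failures is therefore at most
$$O(8^{-5K})+2^K\big(C_L\sqrt{2\varepsilon}\big)^{K/4}.$$
This is $O(8^{-5K})$ for small $\varepsilon$. There are $O(8^{4K})$ grid points, so Borel–Cantelli and (L2) finish the proof. ∎

Fix these constants $M,\delta,p_0$ from now on.

## 5. Subsequential limits and the Markov property

Let $X_n$ have law $\mathbb P_m$. We consider two regimes:

* **(R)** $n$ is a power of two and $m$ is uniform in $(n/2,n]$;
* **(F)** $m=n$.

Put $d_n=d^\circ/(c_{\rm wp}n^{1/4})$. Sample i.i.d. uniform cusps $x_1,x_2,\dots$, and use the first three to normalize the embeddings $u_n,\iota_n$.

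For a surface $X$ with $m+2$ cusps, let $\operatorname{Mod}_\delta(X)$ be the modulus of all paths of $d^\circ$-diameter at least $1+\delta c_{\rm wp}m^{1/4}$. It is finite. For a small $p>0$, fixed in Proposition 5.3, define in regime (R)
$$q_n=\inf\{a\ge1:\mathbb P(\operatorname{Mod}_\delta(X_n)>a)\le p\},\qquad a_n=\max_{n'\le n}q_{n'}, \tag{5.1}$$
where $n'$ runs over powers of two. In regime (F), $a_n$ will be a constant.

### Records

A *test family* consists of the paths joining $I$ to $J$ within $O$, where $I,J,O$ are finite unions of $d_n$-balls with rational radii centred at sample cusps. The *record* of a sampled surface is the following countable list of elements of $[0,\infty]$:

1. $m/n$, the distances $d_n(x_i,x_j)$, and the covering radii of $\{x_1,\dots,x_k\}$;
2. $\operatorname{Mod}_\delta$ and the moduli of the test families, both as they stand and divided by $a_n$;
3. $|u(x_i)-u(x_j)|$, $|\iota(x_i)-\iota(x_j)|$, and the moduli of continuity of $u$ and $u^{-1}$ with respect to $d_n$, at rational arguments.

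### Surgery

Let $(x,o,b,b')$ be four sample cusps with distinct indices, and consider the tree with origin $x$ and root $o$. Following the blob decomposition of [BC], call an internal edge *good* if both opposite angles are acute. Let $e$ be the first good edge on the path to $b$ from the branch point of $o,b,b'$.

Cutting $e$ gives an *inside tree*, containing $b$, and an *outside tree*. In each, $e$ becomes a leaf edge. They encode the surfaces $X'$ and $X''$ obtained by cutting $X_n$ along $e^*$ and capping each side with a punctured monogon. Each is sampled by the remaining $x_i$ on its side, so each has a record. Let $s$ and $s'$ be the sizes of the two trees divided by $n$.

**Lemma 5.1.**

*(a) The edge $e$ exists with probability tending to one, and the number of edges before it is tight.*

*(b) In regime (R), the two marked trees have joint law*
$$(1+o(1))\,\varphi(s+s')\,\alpha_n\otimes\beta_n,\qquad \varphi(t)=Ct^{-1/2}\mathbf 1_{[1/2,1]}(t).$$
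*Here $\beta_n$ gives mass $O(1/n)$ to each size. After forgetting the mark, $\alpha_n\le C\nu_n$, where $\nu_n=n^{-1/2}\sum_{m\le n}m^{-1/2}\mathbb P_m$.*

*(c) Outside an event of arbitrarily small probability, the law of $X'$ is bounded by a constant times $\nu_n$, in both regimes. The same holds for $X''$ in regime (R).*

*Proof.* Give each non-root leaf weight $\zeta\le\zeta_c$. Let $F_\zeta(\theta)$ be the total weight of the trees that can be attached to an edge with opposite angle $\theta$. Then
$$F_\zeta(\theta)=\zeta+\iint_{\theta<\beta+\beta'<\pi}F_\zeta(\beta)F_\zeta(\beta')\,d\beta\, d\beta'.$$
The transfer operator along a branch is
$$T_\zeta f(\theta)=2\iint_{\theta<\beta+\beta'<\pi}f(\beta)F_\zeta(\beta')\,d\beta\,d\beta'.$$
Its kernel is bounded and strictly positive. For $\zeta<\zeta_c$, the bounded function $\partial_\zeta F_\zeta$ satisfies $\partial_\zeta F_\zeta=1+T_\zeta\partial_\zeta F_\zeta$. So $T_\zeta$ has spectral radius at most one. Since $F_\zeta/F_{\zeta_c}\to1$ uniformly, the same holds at $\zeta_c$.

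Forbidding good edges removes the region $\theta<\pi/2<\beta+\beta'$. By Jentzsch's theorem, this strictly lowers the spectral radius. So at $\zeta_c$, a chain of $k$ non-good edges, with all trees hanging from it, has total weight $O(\varrho^k)$ for some $\varrho<1$.

Rooted trees of size $j$ with one marked leaf have weight $O(j^{-1/2})$. Those of size $m$ with two marked leaves have weight asymptotic to $Cm^{1/2}$. Dropping the constraints between pieces, the trees whose first $k$ edges towards $b$ are non-good have weight at most
$$C\varrho^k\max_{j\le m}\sum_{j_1+j_2+j_3=j}(j_1j_2j_3)^{-1/2}\le C\varrho^km^{1/2}.$$
The length of the path to $b$ tends to infinity by (T2), so (a) follows. The same bound with two factors shows that the outside trees of any given size have weight $O(1)$.

At a good edge the angle constraint holds automatically, so the weight factorizes. Let $\alpha_n$ and $\beta_n$ be the inside and outside weights, restricted to sizes at most $n$ and multiplied by $n^{-1/2}$ and $n^{-1}$. This gives (b), and also (c) for $X'$.

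For $X''$, restrict to the event that at most $k$ edges precede $e$ and the tree has height at most $k\sqrt n$. Given the unmarked outside tree of size $j$, there are then $O_k(j\sqrt n)$ choices of $(b',e)$. This gives (c) for $X''$. ∎

### Passing to the limit

Pass to a subsequence along which the record of $X_n$, and all the records and marked snakes arising from all quadruples, converge jointly in law. Realize the convergence almost surely.

By (T2) and (L1), the limiting distance matrix is $(D_h(\xi_i,\xi_j))$. Here $h$ is a sphere field of area $\lim m/n$, $(\xi_1,\xi_2,\xi_3)=(0,1,\infty)$, and the other $\xi_i$ are sample points. Choose $(h,(\xi_i))$ conditionally independently of everything else, given that matrix. Put $\mathcal H=\sigma(h,(\xi_i))$.

There are continuous maps $\pi_n:\bar X_n\to S^2$ with
$$\pi_n(x_i)\to\xi_i,\qquad\sup_{v,w}|d_n(v,w)-D_h(\pi_nv,\pi_nw)|\to0.$$
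To construct them, take a partition of unity subordinate to small balls around $x_1,\dots,x_{k_n}$, with $k_n\to\infty$ slowly. Average the $\xi_i$ in $\mathbb R^3$ and project radially.

We call $\pi_n$ the *projection*. Every path in $S^2$ is a uniform limit of projections of paths in $\bar X_n$, with any endpoints whose projections converge to its endpoints. This follows by joining nearby lifts with geodesics. We call this *path lifting*.

Every cell $U$ arises from a quadruple. Take $o=x_3$, take $b$ with limit in $U$, and take $b'$ with limit in the other bounded component.

**Lemma 5.2.** *The inside snake converges to $\omega_U$. For compact $Q\subset U$ there is $r>0$ such that, for large $n$, all $d_n$-balls of radius at most $r$ centred in $\pi_n^{-1}(Q)$ lie inside $e^*$ and are also balls of $X'$. The same holds for $U^{\rm ext}$ and $X''$.*

*Proof.* The first claim follows from Lemma 5.1(a). For the others, we show that the projection of $e^*$ accumulates only on $G$.

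Lift to the upper half-plane with $x$ at $\infty$. The complement of the tree lifts to the region above a chain of circular arcs, one for each side of each edge, in contour order. The circle of an edge $f$ has radius proportional to $1/\lambda_f$, and $f^*$ is the vertical line through its top. Both angles at $e$ are acute, so the top $y_e$ lies on $e$. Hence $e^*$ consists of two shortest paths from $y_e$ to $x$.

Consecutive circles meet. So the tops belonging to two edges $f,f'$ are at distance at most
$$\log\lambda_f+\log\lambda_{f'}-2\min\log\lambda+O(\log n),$$
where the minimum is over the contour between them. For a leaf edge, the top is within bounded distance of the unit horocycle of that leaf.

By (T2), $y_e$ is therefore within $o(n^{1/4})$ of the next leaf in contour order, and $\pi_n(y_e)\to y$. The two halves of $e^*$ can then accumulate only on geodesics from $y$ to $x$, which lie in $G$.

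Now join points of $Q$ to the limit of $b$ within $U$, and lift these paths. They avoid $e^*$, which proves the claim for $U$. For $U^{\rm ext}$, use $o$ and $b'$. ∎

For compact $I,J\subset O\subset S^2$, let $\Gamma_n^\varepsilon(I,J;O)$ be the paths whose projection joins the $\varepsilon$-neighbourhoods of $I$ and $J$ within that of $O$. Define
$$\mathsf M(I,J;O)=\lim_{\varepsilon\to0}\limsup_n\operatorname{Mod}\Gamma^\varepsilon_n(I,J;O).$$
Define $\mathsf M^a$ in the same way, with the modulus divided by $a_n$.

For $\varepsilon'<\varepsilon$, some fixed test family lies between $\Gamma_n^{\varepsilon'}$ and $\Gamma_n^\varepsilon$ for all large $n$. So $\limsup$ may be replaced by $\liminf$, and $\mathsf M,\mathsf M^a$ can be read from the record and the $\xi_i$. By Lemma 5.2, the inside record suffices when $O\subset U$, and the outside record suffices when $O\subset U^{\rm ext}$.

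For a disc $B$, write $\mathsf M^a(B)=\mathsf M^a(\bar B,\partial(2B);\overline{2B})$.

**Proposition 5.3 (Markov property).** *In regime (R) there is a kernel $\mathsf K$, invariant under time reversal, with the following property. Given $\mathcal H$ and the outside record of a cell $U$, its inside record has law $\mathsf K(\omega_U,\cdot)$. Here $\omega_U$ carries the times of its sample points.*

*Let $\kappa(\omega)$ be the $\mathsf K(\omega,\cdot)$-probability that $\lim\operatorname{Mod}_\delta(X')/a_n>1$, and put $\kappa=0$ for durations above one. If $p$ is a small enough absolute constant, then $\kappa$ satisfies (4.2).*

*Proof.* Along a further subsequence, the images of $\alpha_n$ and $\beta_n$ under the map to (marked snake, record) converge to finite measures $\alpha$ and $\beta$. Their duration marginals have no atoms. So the limiting joint law is $\varphi(s+s')\,\alpha\otimes\beta$.

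Let $\mathsf K$ be the conditional law under $\alpha$ of the record given the marked snake. Mirroring the inside tree preserves both $\alpha_n$ and the record, so $\mathsf K$ is invariant under time reversal.

Given both sides, the indices of the sample points falling inside form a Bernoulli sequence with parameter $s/(s+s')$. This sequence and the two marked snakes determine the distance matrix. So the inside record has law $\mathsf K(\omega_U,\cdot)$ given these data, $\mathcal H$, and the outside record. By Lemma 4.1 this law is $\mathcal H$-measurable, which proves the first claim. The sample times are independent and uniform given the tree, so $\kappa$ does not depend on them.

By (B3), the joint law of the inside snake and $s'$ is a fixed multiple of $\varphi(s+s')s^{-1/2}\,ds\,\mathbb N_s\,ds'$. Hence the snake marginal of $\alpha$ is $c\,s^{-1/2}ds\,\mathbb N_s$ on $0<s<1$, and the duration marginal of $\beta$ is $c'\,ds'$, with $cc'$ fixed. Lemma 5.1(b) bounds $c'$ above, so $c$ is bounded below by an absolute constant.

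Finally, $\alpha_n\le C\nu_n$ and (5.1) give
$$c\int_t^{2t}s^{-1/2}\,\mathbb N_s(\kappa)\,ds\le Cp\sqrt t .$$
This implies (4.2) for small $p$. ∎

Sections 6–8 concern regime (R).

## 6. An upper bound on moduli

**Proposition 6.1.** *Almost surely, for every $z\in\mathbb C\setminus\{0,1\}$ there are arbitrarily small discs $B$ with $z\in\frac13B$ and $\mathsf M^a(B)\le M$.*

*Proof.* Let $(U_i,B_i)$ be a barrier at $(z,r)$. Subadditivity of modulus gives
$$\mathsf M^a(B(z,r/5))\le\sum_i\mathsf M^a(B_i). \tag{6.1}$$
Let $X_i'$ be the inside surface of $U_i$. By Lemma 5.2 and the second barrier condition,
$$\mathsf M^a(B_i)\le\lim\operatorname{Mod}_\delta(X_i')/a_n. \tag{6.2}$$

Take one pair $(U_i,B_i)$ from each of several barriers at $(z,8^{-k})$, with distinct $k$. Each $\overline{2B_j}$ lies in $U_i^{\rm ext}$ for $i\ne j$. Applying Proposition 5.3 to one cell at a time gives
$$\mathbb P\big(\mathsf M^a(B_i)>1\text{ for all }i\mid\mathcal H\big)\le\prod_i\kappa(\omega_{U_i}).$$

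Sum this over the choices of one pair from each barrier supplied by Proposition 4.3. For a grid point $z$, the conditional probability that $\mathsf M^a(B(z,8^{-k}/5))>M$ for all $k\in(K,2K]$ is then at most $8^{-5K}$. Conditional Borel–Cantelli over the $O(8^{4K})$ grid points finishes the proof. ∎

**Corollary 6.2.** *Almost surely, for every lower semicontinuous $g:S^2\to(0,\infty]$ in $L^2$, there are conformal metrics $\rho_n$ on $\bar X_n$ with the following properties.*

*(a) $\limsup a_n^{-1}\int\rho_n^2\le C\int g^2$, with $C$ an absolute constant.*

*(b) If paths $\sigma_n$ have $\rho_n$-length at most $\ell$, then a subsequence of their projections, suitably parametrized on $[0,1]$, converges uniformly. The limit is $(\ell/\min g)$-Lipschitz and has $g$-length at most $\ell$.*

*Proof.* First let $g\ge0$ be a continuous Euclidean density with compact support in $\mathbb C\setminus\{0,1\}$. By Proposition 6.1 and Vitali's lemma, cover the support by finitely many arbitrarily small discs $B_i$, of radii $r_i$, such that $\mathsf M^a(B_i)\le M$ and the discs $\frac13B_i$ are disjoint.

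For large $n$, choose metrics $\rho_{n,i}$ of area at most $(M+1)a_n$ that are admissible for paths whose projection crosses $2B_i\setminus B_i$. Put
$$\rho_n=\max_i\,3r_i\Big(\sup_{2B_i}g\Big)\rho_{n,i}.$$
Then $a_n^{-1}\int\rho_n^2\le C\int g^2$, up to an error that vanishes with $\max r_i$.

Split any path as follows. When its projection is in the support of $g$, choose a disc $B_i$ containing the current point and run until it leaves $2B_i$. Otherwise, run until it reaches the support. The $\rho_n$-length of each completed piece is at least the $g$-distance between its projected endpoints. So the same holds for the whole path, up to an error $3\max r_i\max g$.

For general $g$, take continuous $g_k\uparrow g$ with $g_k\ge\min g$. Cutting $g_k$ off in small enough neighbourhoods of $0,1,\infty$ changes its distances by at most $1/k$. Apply the construction with $k\to\infty$ slowly. This gives (a).

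For (b), parametrize $\sigma_n$ proportionally to $\rho_n$-length plus $1/n$ times the original parameter. The projections are asymptotically equicontinuous. Any limit has $g_k$-length at most $\ell$ for every $k$, and monotone convergence completes the proof. ∎

## 7. The conformal structure does not degenerate

A *line field* is a measurable function $\vartheta$ on $\mathbb C\setminus\{0,1\}$. It takes the value $e^{2i\theta}$ to denote the direction $\theta$, and $0$ to denote no direction. Suppose $\vartheta$ is a jointly measurable function of $z$, $h$, $(\xi_i)$ and the record. Call it *natural* if the following hold.

* Permuting finitely many sample indices changes $\vartheta$ only through the Möbius map that restores the normalization.
* For each cell $U$ in a disc $\Delta$, the restriction $\vartheta|_U$ is a fixed function of the inside record and of the field and sample points in $\Delta$.
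* The restriction of $\vartheta$ to $U^{\rm ext}$ is determined by $\mathcal H$ and the outside record.

**Lemma 7.1.** *Almost surely, a natural line field vanishes almost everywhere.*

*Proof.* Fix $z\ne z'$. By Lemma 4.2, $z$ almost surely lies in a cell $U$ with $z'\in U^{\rm ext}$. By Proposition 5.3, $\vartheta(z)$ and $\vartheta(z')$ are conditionally independent given $\mathcal H$. So $\int_B\vartheta$ has zero conditional variance for every disc $B$. Hence, for almost every $z$, $\vartheta(z)=\mathbb E[\vartheta(z)\mid\mathcal H]$ almost surely.

Let $\Delta$ be any small disc containing $z$. By Lemma 4.1 and Proposition 5.3, this conditional expectation is a function of the field and sample points in $\Delta$. The Hewitt–Savage law removes the dependence on the sample points. So $\vartheta(z)$ is measurable for the germ $\sigma$-field at $z$. By (L2), $\vartheta$ agrees almost everywhere with a deterministic line field.

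Exchange the indices $1,2,3$ with $4,5,6$. This preserves the joint law. So the deterministic field is invariant under the Möbius map sending $(\xi_4,\xi_5,\xi_6)$ to $(0,1,\infty)$. The law of that map has full support. By continuity in measure, the field is invariant under all Möbius maps. Translations make it constant, and rotations make it zero. ∎

Let $R(z,\theta,r,\eta)$ be the closed rectangle centred at $z$, with half-length $r$ in direction $\theta$ and half-width $\eta r$. Write $\mathsf M(R)$ for the value of $\mathsf M$ on lengthwise crossings of $R$. Call $\theta$ *conducting at $z$* if, for every $\eta\in(0,1)$, we have $\mathsf M(R(z,\theta,r,\eta))=\infty$ for all small $r$.

**Lemma 7.2.** *Almost surely, the points with a conducting direction form a set of zero area.*

*Proof.* We first show that no point has two conducting directions. Otherwise there are two thin transverse rectangles centred at $z$, of equal half-length $r$, whose families $\Gamma_1,\Gamma_2$ of the form $\Gamma_n^\varepsilon$ both have modulus tending to infinity. Here $\varepsilon$ is small and fixed.

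For large $n$, every path in $\Gamma_1$ meets every path in $\Gamma_2$. To see this, join their four endpoints cyclically by lifting arcs near $\partial B(z,r)$. Join each endpoint to $x_3$ by lifting an outward ray. The result is a drawing of the complete graph $K_5$ on the sphere $\bar X_n$. By the van Kampen–Flores theorem, two edges with no common vertex intersect. All such pairs except the two given paths have disjoint projections, so the given paths meet.

Let $\ell_i>0$ be the infimum of the spherical diameters in $u_n\Gamma_i$, and suppose $\ell_1\le\ell_2$. Fix a path in $u_n\Gamma_1$ of diameter at most $2\ell_1$, and a ball of radius $3\ell_1$ centred on it. Every path in $u_n\Gamma_2$ has length at least $\ell_1/2$ in this ball. Hence $\operatorname{Mod}\Gamma_2\le36\pi$, a contradiction.

The conducting direction thus defines a line field. It is measurable because $\mathsf M(R)$ is upper semicontinuous in $R$. It is Möbius covariant because the image of a crossing of a small thin rectangle contains a crossing of a shorter, wider one. The locality conditions follow from the discussion before Proposition 5.3. Lemma 7.1 applies. ∎

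**Proposition 7.3.** *The sequence $a_n$ is bounded.*

*Proof.* Otherwise, choose the subsequence so that $a_n=q_n\to\infty$. Fix a realization, and fix $\eta,\varepsilon>0$. Let $O$ be an open set of area at most $\varepsilon^2\eta^2$ containing $0,1,\infty$ and all points with a conducting direction. Put $g=\varepsilon+(2/\eta)\mathbf 1_O$, so that $\int g^2=O(\varepsilon^2)$.

Let $\mathcal K$ be the compact set of $(1/\varepsilon)$-Lipschitz paths $[0,1]\to S^2$ with diameter at least $\eta$ and $g$-length at most one. Each has length at most $\eta/2$ in $O$. So each has a non-zero derivative at some point outside $O$, and its direction there is not conducting. The path therefore crosses, lengthwise, a rectangle $R$ with $\mathsf M(R)<\infty$.

For some $\varepsilon'>0$, the crossing families $\Gamma_n^{\varepsilon'}$ of $R$ have bounded modulus for large $n$. By compactness, finitely many such families suffice for $\mathcal K$: every path whose projection is close enough to $\mathcal K$ has a subpath in one of them.

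Take $\rho_n$ from Corollary 6.2, and consider the paths whose projection has diameter at least $\eta$. For large $n$, those of $\rho_n$-length at most one project close to $\mathcal K$, so they have modulus $O(1)$. For the others, $\rho_n$ is admissible. The total modulus is thus at most $C\varepsilon^2a_n+O(1)$.

Since $\eta$ and $\varepsilon$ are arbitrary, $\operatorname{Mod}_\delta(X_n)/a_n\to0$ almost surely. But (5.1) gives $\mathbb P(\operatorname{Mod}_\delta(X_n)>a_n/2)>p$ for large $n$. This is a contradiction. ∎

## 8. Identifying the embeddings

Return to an arbitrary convergent subsequence in regime (R).

**Proposition 8.1.** *Almost surely, every subsequence has a further subsequence along which $u_n-\psi\circ\pi_n\to0$ and $\iota_n-\chi\circ\pi_n\to0$ uniformly. Here $\psi$ and $\chi$ are quasiconformal homeomorphisms of $S^2$ fixing $0,1,\infty$.*

*Proof.* Let $E,F\subset S^2$ be disjoint compact sets. Suppose the projections of $E_n,F_n\subset\bar X_n$ accumulate only on $E$ and $F$ respectively. Modulus can be computed with positive lower semicontinuous metrics. So Corollary 6.2 and Proposition 7.3 give
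$$\limsup_n\operatorname{Mod}(E_n,F_n)\le C\operatorname{Mod}(E,F). \tag{8.1}$$

Suppose $\pi_nv_n$ and $\pi_nv_n'$ both tend to $z$. Join $v_n$ to $v'_n$ by paths $E_n$ whose projections shrink to $z$. Let $F_n$ join two of $x_1,x_2,x_3$, by lifting a path that avoids $z$. Then $\operatorname{Mod}(E_n,F_n)\to0$. The diameter of $u_nF_n$ is bounded below, so that of $u_nE_n$ tends to zero. This equicontinuity gives a continuous surjective limit $\psi$.

If a fibre of $\psi$ has two points, then it has two boundary points. Take disjoint closed discs around them. Their images are non-trivial continua that intersect. Lifting suitable paths in these discs makes the left side of (8.1) infinite, while the right side is finite. So $\psi$ is a homeomorphism.

Now (8.1) gives $\operatorname{Mod}(\psi E,\psi F)\le C\operatorname{Mod}(E,F)$, so $\psi$ is quasiconformal. The cusps become dense under $u_n$, and Proposition 3.1 gives $\chi$. ∎

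The record and the $\xi_i$ determine $\psi$ and $\chi$ up to complex conjugation.

**Proposition 8.2.** *Almost surely, $\psi$ and $\chi$ are conformal.*

*Proof.* By Proposition 8.1, in every subsequential limit of regime (R), the limiting moduli of continuity of $u$ and $u^{-1}$ tend to zero at zero. The covering radii also tend to zero. The measure $\nu_n$ is comparable to a summable mixture of laws of regime (R) at dyadic scales. So Lemma 5.1(c) transfers these properties to $X'$ and $X''$.

Fix a cell $U$. By Lemma 5.2, the uniformizations of $X'$ converge on $U$, along subsequences, to a locally injective continuous map $\psi'$. By Proposition 3.1, the Rivin embeddings of $X'$ converge on $U$ to a map $\chi'$, which is $\psi'$ followed by a quasiconformal map. The inside record and the sample points in $U$ determine $\psi'$ and $\chi'$ up to conjugation.

The map $\psi'\circ\psi^{-1}$ is a locally uniform limit of holomorphic maps, so it is locally conformal. It follows that $\chi'\circ\chi^{-1}$ is locally quasiconformal. This last map is the limit of isometries between pieces of the polyhedra of $X_n$ and $X'$. Lemma 5.2 and equicontinuity in both directions give the hypotheses of Theorem 3.3. So $\chi'\circ\chi^{-1}$ is locally conformal too. The same argument applies to $U^{\rm ext}$ and $X''$.

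Let $\vartheta_\psi$ be the direction of greatest stretching of $D\psi$, and set it to zero where this is undefined. Define $\vartheta_\chi$ likewise. Post-composition with conformal maps does not change these fields. By the preceding paragraph, both are natural. By Lemma 7.1, both vanish almost everywhere, so the quasiconformal maps $\psi$ and $\chi$ are conformal. ∎

The maps $\psi$ and $\chi$ fix $0,1,\infty$. Also, $\chi\circ\psi^{-1}$ preserves orientation, as a limit of orientation-preserving homeomorphisms. So either both are the identity or both are complex conjugation. Thus, almost surely,
$$\sup|\iota_n-u_n|\to0,\qquad\min\big(\sup|u_n-\pi_n|,\ \sup|\bar u_n-\pi_n|\big)\to0. \tag{8.2}$$

## 9. A fixed number of cusps

For a marked snake $\omega$, let $\Phi_\omega$ be the LQG embedding of the Brownian sphere it encodes. By (L1), $\Phi_\omega$ is a function of $\omega$ up to conjugation.

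By (8.2), in every subsequential limit of regime (R), both embeddings converge uniformly to $\Phi_\omega$, up to conjugation. This is a property of the marked snake and items 1 and 3 of the record. By Lemma 5.1(c), it also holds for every inside surface $X'$, in both regimes.

Now take a convergent subsequence in regime (F). For a snake $\omega$ of duration $s$ and a Möbius map $\tau$, let $\ell_\tau>0$ be the least spherical distance between the $\tau\circ\Phi_\omega$-images of two points at distance at least $\delta s^{1/4}$. Put $\Lambda(\omega)=\inf_\tau4\pi/\ell_\tau^2$. Using constant spherical metrics gives
$$\limsup\operatorname{Mod}_\delta(X')\le\Lambda(\omega_U).$$

The function $\Lambda$ is finite, independent of the marks, and invariant under scaling and time reversal. Choose a constant $a\ge1$ so large that $\kappa=\mathbf 1_{\{\Lambda>a\}}$ satisfies (4.2), and put $a_n=a$.

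A barrier of cost less than one then has $\Lambda(\omega_{U_i})\le a$ for every $i$. So Proposition 4.3, together with (6.1) and (6.2), gives Proposition 6.1 in regime (F). Corollary 6.2 and Proposition 8.1 follow as before, since they use only Proposition 6.1 and the boundedness of $a_n$. We obtain quasiconformal limits $\psi$ and $\chi$.

As in the proof of Proposition 8.2, on each cell $U$ these limits differ from $\psi'$ and $\chi'$ by locally conformal maps. Up to conjugation, both $\psi'$ and $\chi'$ send the point of $U$ with contour time $t$ to $\Phi_{\omega_U}(t)$.

This last map is a function of $(h,(\xi_i))$, and is unchanged when a constant is added to $h$. It is almost surely locally conformal in regime (R), by Proposition 8.2 and its proof. The fields in the two regimes differ only by an additive constant, so it is locally conformal in regime (F) as well. By Lemma 4.2, the cells cover almost every point. Hence $\psi$ and $\chi$ are conformal, and (8.2) holds in regime (F).

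By (T2), the projected empirical measure of the cusps converges to $\mu_h$, and the projected distances converge uniformly to $D_h$. With (8.2), this gives the convergence in Theorem 1 modulo complex conjugation. The Weil–Petersson law and the law of $h$ are both invariant under reflection, so the convergence holds without this ambiguity. Every subsequence has a further subsequence to which the argument applies. This proves Theorem 1. ∎
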